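\documentclass{elsarticle}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{tm}{Theorem}[section]
\newtheorem{rk}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newproof{proof}{Proof}

\newcommand{\bi}{\mathbf i}
\newcommand{\bk}{\mathbf k}
\newcommand{\ff}{\mathbf f}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\VV}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{frontmatter}

\title{Stochastic Symplecticity and Weak Turbulence for the Cubic Schr\"odinger Equation with White Noise Dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the longtime growth of solutions to the cubic Schr\"odinger equation with white noise dispersion on an interval with Dirichlet boundary conditions. The initial datum is drawn from a Gaussian measure of arbitrary smoothness and size. Almost surely, along a set of times of density one, the whole charge moves to frequencies $t^{1/4+o(1)}$, and the $H^r$ norm equals $t^{r/4+o(1)}$ for $0<r\le1$. The proof rests on a fluctuation inequality which follows from the stochastic symplectic structure. We also show that the symplectic Lie splitting scheme does not reproduce this law: its mean kinetic energy grows exponentially for every step size.
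\end{abstract}

\end{frontmatter}

\section{Introduction}

A signal in an optical fiber whose dispersion fluctuates rapidly around zero is modeled, in the diffusion limit, by the nonlinear Schr\"odinger (NLS) equation with white noise dispersion
\begin{align}\label{nls}
\bi\,du+u_{xx}\circ dW(t)+|u|^2u\,dt=0,
\end{align}
where $W$ is a real Brownian motion (see \cite{DD10,Mar06}). Global well-posedness is proved in \cite{DD10} on the line and in \cite{CG15,Ste22} on the circle. Other nonlinearities and modulations are treated in \cite{DT11,Rob24}, and numerical methods in \cite{BDD15,CD17,LV20}.

Much less is known about large times. Cui, Hong, Liu and Zhou \cite{CHLZ17} found that Eq. \eqref{nls} has a stochastic symplectic structure, and they built schemes that preserve it with longtime computation in mind. In their simulations on a bounded interval, the pulse eventually spreads out and dispersion appears to take over. The decay results of \cite{DGM21} concern small data and high powers on the line. On a bounded interval the charge cannot escape in space, and the question is whether it escapes in frequency. It does not do so if the nonlinearity is removed. Nor does it if $W(t)$ is replaced by $t$, because the equation is then integrable. We are not aware of an earlier result that exhibits even one solution of Eq. \eqref{nls} with an unbounded Sobolev norm.

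This is the stochastic form of Bourgain's question on the growth of Sobolev norms \cite{Bou00}. For deterministic NLS equations in higher dimension, special solutions with growing norms are constructed in \cite{CKSTT10,GK15,HPTV15}. The closest result to ours is that of Erdo\u gan, Killip and Schlag \cite{EKS03}. They obtain growth of order $t^{r/4}$ in the mean for a \emph{linear} Schr\"odinger equation on the circle with a small Markovian potential.

In this paper we answer the question for Eq. \eqref{nls} on $(0,\pi)$ with Dirichlet boundary conditions, with no smallness assumption and with the exact exponent. Let $u_0$ be a smooth function plus a Gaussian perturbation, which may be arbitrarily small and have any prescribed Sobolev regularity. Then almost surely (see Theorem \ref{main} for details)
\begin{align*}
u(t)\rightharpoonup0\ \text{ in }L^2,\qquad
\|u(t)\|_{H^r}=t^{\frac r4+o(1)},\quad 0<r\le1,
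\end{align*}
as $t\to\infty$ along a set of density one. The upper bound holds for all large $t$. In contrast, the mean kinetic energy of the Lie splitting scheme of \cite{CHLZ17} grows exponentially (Theorem \ref{lie}).

The proof has three parts. First, since the flow preserves volume, a time average can differ from the average along the linear flow only by producing entropy. We bound the total entropy production by a power of the frequency. The inequality behind this combines the fluctuation theorems of statistical mechanics \cite{Jar97,Sei05} with the forward--backward decomposition of \cite{LZ88}, and the entropy bound uses modified energies in the spirit of \cite{Tzv15}. Second, the averaged drift of the kinetic energy is a positive functional $Z$. This is the sixth order term of the Birkhoff normal form of the deterministic equation, known from \cite{BFG20}. If the charge is spread evenly over frequencies up to $\lambda$, then $Z\approx\lambda^{-2}$, which suggests $\lambda^4\approx t$. Third, $Z$ is much larger when the spectrum has dense clusters. To rule out faster growth we construct, by isotonic regression \cite{BBBB72}, a modified kinetic energy which ignores the dynamics inside clusters.

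Section \ref{sym} derives the averaging principle from the symplectic structure. Section \ref{growth} proves the growth law. Section \ref{scheme} treats the splitting scheme, and Section \ref{con} lists what remains open.

\section{Symplectic Structure and Entropy Production}
\label{sym}

We extend $u$ to an odd function on $\T=\R/2\pi\Z$. Integrals over $\T$ are normalized, and $H^r$ denotes the odd functions in $H^r(\T)$. Write $u=\sum_ku_ke^{\bi kx}$, so that $u_{-k}=-u_k$, and set
\begin{align*}
I_k=|u_k|^2,\qquad E_\omega=\sum_k\omega(k)I_k,\qquad Q=\sum_kI_k,\qquad K=\sum_kk^2I_k .
\end{align*}
Let $g=g(u)=|u|^2u$ and $S(a)=\exp(\bi a\partial_x^2)$. The group $S$ is $2\pi$-periodic. For every path, $S(-W(t))u(t)$ solves an ordinary differential equation in $H^1$ with a locally Lipschitz right-hand side. Hence there is a unique maximal mild solution. It conserves the charge $Q$, and it can cease to exist only if $K$ is unbounded.

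Let $\Pi_N$ be the projection onto $|k|\le N$ and $\VV_N=\Pi_NH^1$, with complex coordinates $u_1,\dots,u_N$. The Galerkin system is
\begin{align}\label{gal}
du=\bi\,u_{xx}\circ dW+\bi\,\Pi_Ng(u)\,dt,\qquad u(0)=\Pi_Nu_0 .
\end{align}
It conserves $Q$. By the Gronwall inequality, its solutions converge to that of Eq. \eqref{nls} in $H^1$, uniformly on compact subintervals of the maximal interval. We work with Eq. \eqref{gal} unless stated otherwise, and all constants are independent of $N$.

The flow $\Phi_{t',t}$ of Eq. \eqref{gal} depends only on the increments of $W$ in $[t',t]$. It is symplectic (compare \cite{CHLZ17}). We need only that it preserves Lebesgue measure, which holds because $S(a)$ is unitary and the Hamiltonian field $\bi\Pi_Ng$ is divergence free.

For a function $G$ on $\VV_N$ define
\begin{align*}
AG(u)=\frac d{da}\Big|_{a=0}G(S(a)u),\qquad BG(u)=DG(u)[\bi\Pi_Ng(u)],
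\end{align*}
and let $\av G(u)=\frac1{2\pi}\int_0^{2\pi}G(S(a)u)\,da$. For smooth $G$, the It\^o formula reads
\[
dG=AG\,dW+\big(\tfrac12A^2G+BG\big)dt .
\]

A \emph{quadruple} is a vector $\bk=(k_1,\dots,k_4)$ of integers in $[-N,N]$ with $k_1-k_2+k_3-k_4=0$, for which $m=k_2-k_1$ and $n=k_4-k_1=k_3-k_2$ are nonzero. Its \emph{hull} is the interval $[\min k_j,\max k_j]$. We put
\begin{gather*}
\Omega=k_1^2-k_2^2+k_3^2-k_4^2=2mn,\qquad u_\bk=u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4},\\
\theta_\omega=\frac{\omega(k_1)-\omega(k_2)+\omega(k_3)-\omega(k_4)}{\Omega},\qquad
F_\omega=-\bi\sum_\bk\frac{\theta_\omega}\Omega\,u_\bk .
\end{gather*}
The function $F_\omega$ is real. We have $Au_\bk=-\bi\Omega u_\bk$ and $BE_\omega=-\frac\bi2\sum_\bk\theta_\omega\Omega u_\bk$, so that $\frac12A^2F_\omega=-BE_\omega$. Therefore
\begin{gather}
d(E_\omega+F_\omega)=AF_\omega\,dW+BF_\omega\,dt,\label{mod}\\
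AF_\omega=-\sum_\bk\theta_\omega u_\bk,\qquad
BF_\omega=-4\,\mathrm{Re}\sum_\bk\frac{\theta_\omega}\Omega\,u_{k_1}\bar u_{k_2}u_{k_3}\overline{g_{k_4}} .\label{AB}
\end{gather}
For $\omega(k)=k^2$ we have $\theta_\omega=1$, and we write $F$ for $F_\omega$. The Cauchy--Schwarz inequality, with the first and third factors paired with $1/m$, gives
\begin{align}\label{cs}
\sum_\bk\frac{|\alpha^1_{k_1}\alpha^2_{k_2}\alpha^3_{k_3}\alpha^4_{k_4}|}{|mn|}\le C\prod_{j=1}^4\|\alpha^j\|_{\ell^2}.
\end{align}
We also use $\|u\|_{L^\infty}^2\le(\sum_k|u_k|)^2\le C\sqrt{QK}$.

\begin{prop}\label{glob}
For $u_0\in H^1$, the solution of Eq. \eqref{nls} is a.s. global, and $\E K(u(t))\le C(u_0)(1+t)^2$.
\end{prop}

\begin{proof}
By \eqref{AB} and \eqref{cs}, $|F|\le C$ and $|BF|\le C\sqrt K$. Hence \eqref{mod} gives $\E K(u(t\wedge\sigma))\le C(1+t)^2$ for Eq. \eqref{gal} and every stopping time $\sigma$. In particular $K$ reaches $R^2$ before time $t$ with probability at most $C(1+t)^2R^{-2}$. Let $N\to\infty$ and use Fatou's lemma. \qed
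\end{proof}

We call a function $\Psi$ on $\VV_N$ \emph{admissible} if it is $C^1$ along the orbits of $S$, and both $\Psi$ and $A\Psi$ are Borel and locally bounded. The next inequality is where the symplectic structure enters.

\begin{prop}\label{fluc}
Let $\pi_0,\pi_1$ be positive probability densities on $\VV_N$. Suppose that $u(0)$ has density $\pi_0$ and is independent of $W$, and set
\[
\Sigma_t=\log\pi_0(u(0))-\log\pi_1(u(t)).
\]
Then for every admissible $\Psi$ and every $t>0$,
\begin{align}\label{fl}
\E\exp\Big(-\Sigma_t+\int_0^t\Psi\,dW+\int_0^tA\Psi\,dt'-\frac12\int_0^t\Psi^2\,dt'\Big)\le1 .
\end{align}
\end{prop}

\begin{proof}
Suppose first that $\Psi$ is smooth. Take a uniform partition $(t_j)$ of $[0,t]$ with step $\delta t$ and Brownian increments $\delta W_j$. For fixed $z\in\VV_N$, the point $z_j=\Phi_{t_j,t}^{-1}z$ depends only on the increments of $W$ after $t_j$. Integrating out $\delta W_0,\delta W_1,\dots$ in this order, we get
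\begin{align*}
\E\exp\sum_j\Big(\Psi(z_{j+1})\,\delta W_j-\frac12\Psi(z_{j+1})^2\,\delta t\Big)=1 .
\end{align*}
Multiply by $\pi_1(z)$ and integrate in $z$. For each path, substitute $z=\Phi_{0,t}u(0)$. The Jacobian is one, and so
\begin{align*}
\E\exp\Big(-\Sigma_t+\sum_j\Psi(u(t_{j+1}))\,\delta W_j-\frac12\sum_j\Psi(u(t_{j+1}))^2\,\delta t\Big)=1 .
\end{align*}
The covariation of $\Psi(u)$ and $W$ is $\int A\Psi\,dt'$. Hence the first sum converges in probability to $\int\Psi\,dW+\int A\Psi\,dt'$, and Fatou's lemma gives \eqref{fl}.

For general $\Psi$, convolve with a radial mollifier on $\VV_N$. This commutes with $A$, because $S(a)$ is unitary. The mollifications of $\Psi$ and $A\Psi$ converge locally boundedly and almost everywhere. Since each $u(t')$ has a density, the three integrals in \eqref{fl} converge in probability, and Fatou's lemma applies again. \qed
\end{proof}

From now on, fix $s\ge2$ and $c_0>0$, and let
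\begin{align}\label{data}
u_0=c_0\sum_{k\ge1}k^{-s}\xi_k\,(e^{\bi kx}-e^{-\bi kx}),
\end{align}
where the $\xi_k$ are independent standard complex Gaussian variables, independent of $W$. Let $\pi_0$ be the density of $\Pi_Nu_0$. Fix $b>1$, let $R$ be large and $N\ge R^{10}$, and define
\begin{align*}
\mathcal E=\{Q(u(0))\ge b^{-1},\ K(u(0))\le b\},\qquad
\tau=R^4\wedge\inf\{t:K(u(t))\ge R^2\}.
\end{align*}
On $\mathcal E$ we have $b^{-1}\le Q\le b$. We say that an assertion holds \emph{with high probability} if the part of $\mathcal E$ on which it fails has probability at most $CR^{-1/20}$. Constants may depend on $s$, $c_0$ and $b$.

The following result says that, before time $\tau$, the solution produces much less entropy than $R^2$.

\begin{prop}\label{ent}
There is a positive density $\pi_1$ such that, with high probability, $\Sigma_t\le CR^{1.85}$ for all $t\le\tau$.
\end{prop}

\begin{proof}
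Let $L_0=R^{7/4}$ and $L=R^{1.8}$, fix an integer $j\ge35s+100$, and put
\begin{align*}
w(y)=|y|^{2s}\frac{(y/L)^{2j}}{1+(y/L)^{2j}},\qquad \tilde w(y)=\frac{w(y)}{1+(y/L)^2}.
\end{align*}
Both weights increase with $|y|$ and satisfy $\omega(2y)\le C\omega(y)$. Their second derivatives are bounded by $Cw(y)/y^2$, which also increases with $|y|$. Moreover $w(y)\le R^{-10}$ for $|y|\le L_0$.

Let $\pi_1$ be the centered Gaussian density under which $u_k$ has variance $c_0^2/w(k)$. Since $\sum_{k\ge1}\log(1+(L/k)^{2j})\le CL$ and $w(k)\le|k|^{2s}$,
\begin{align}\label{sig}
\Sigma_t\le CL+\frac1{2c_0^2}\big(E_w(u(t))-E_w(u(0))\big).
\end{align}

We claim that, on $\mathcal E$ and for $t\le\tau$,
\begin{align}\label{claim}
R|F_\omega|+|BF_\omega|\le CR^{-4}(1+E_{\tilde w}),\qquad \omega\in\{w,\tilde w\}.
\end{align}
The number $2\theta_\omega$ is an average of $\omega''$ over the hull. Hence $|\theta_\omega|\le Cw(\kappa)/\kappa^2$ with $\kappa=\max|k_j|$. Put $\alpha_k=|u_k|+R^{-1}|g_k|$. Since $(\sum|u_k|)^2\le CR$, Young's inequality gives
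\begin{align*}
\sum\alpha_k^2\le C,\qquad\sum k^2\alpha_k^2\le CR^2,\qquad\sum\tilde w(k)\alpha_k^2\le CE_{\tilde w}.
\end{align*}
The left side of \eqref{claim} is at most
\begin{align}\label{form}
CR\sum_\bk\frac{w(\kappa)}{\kappa^2|mn|}\,\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}\alpha_{k_4}.
\end{align}

Consider the terms with $D\le\kappa<2D$, where $D$ is dyadic, and put $\varrho_D^2=\sum_{D/3\le|k|<2D}\alpha_k^2$. At least two of the four indices have modulus at least $D/3$. If $|m|,|n|\le D/4$, then all four do, and \eqref{cs} bounds the sum of $\alpha_{k_1}\cdots\alpha_{k_4}/|mn|$ by $C\varrho_D^4\le CR^2D^{-2}\varrho_D^2$. If $|n|>D/4$, we fix $m$ and apply the Cauchy--Schwarz inequality to the sums over $k_1$ and $k_4$ separately. This gives the bound $CD^{-1}\log(2D)\varrho_D^2$. The case $|m|>D/4$ is the same. Thus \eqref{form} is at most
\begin{align*}
C\sum_Dw(D)\varrho_D^2\,\big(R^3D^{-4}+RD^{-3}\log(2D)\big).
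\end{align*}
The terms with $D<L_0$ contribute at most $CR^{-7}$. For $D\ge L_0$ we have $w(D)\le2\tilde w(D)(D/L_0)^2$, so each term is at most $CR^{-4}\tilde w(D)\varrho_D^2$. This proves \eqref{claim}. Similarly, by \eqref{AB},
\begin{align}\label{AFw}
|AF_w|\le CR\sum_k\frac{w(k)}{k^2}I_k\le CR^{-5/2}(1+E_{\tilde w}).
\end{align}

By \eqref{claim}, the process $\mathcal Y=1+E_{\tilde w}+F_{\tilde w}$ is comparable to $1+E_{\tilde w}$. By \eqref{mod}, $\mathbf 1_{\mathcal E}\exp(-CR^{-4}t)\mathcal Y(t)$ is a nonnegative supermartingale up to time $\tau$. Its initial expectation is at most $C\sum_{k\ge1}k^{-2s}\tilde w(k)+C\le CL$. Hence, with high probability, $\mathcal Y\le R^{1.85}$ on $[0,\tau]$.

Now stop the process $E_w+F_w$ at $\tau$ or when $\mathcal Y$ reaches $R^{1.85}$. By \eqref{claim}, both $F_w$ and the integral of the drift are $O(R^{1.85})$. By \eqref{AFw}, the quadratic variation is $O(R^{2.7})$. Doob's inequality and \eqref{sig} complete the proof. \qed
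\end{proof}

We can now replace time averages by averages along the linear flow.

\begin{prop}\label{ave}
Let $\Psi$ and $G$ be admissible, and let $\lambda>0$. With high probability, for all $t\le\tau$ in $R^{-2}\N$,
\begin{align}
\Big|\int_0^tA\Psi\,dt'\Big|&\le\lambda\int_0^t\Psi^2\,dt'+\lambda^{-1}R^{1.9},\label{av1}\\
\Big|\int_0^t\big(G-\av G\big)\,dt'\Big|&\le\pi^2\lambda\int_0^t\av{|G|}^2\,dt'+\lambda^{-1}R^{1.9}.\label{av2}
\end{align}
The constants do not depend on $\Psi$, $G$ or $\lambda$.
\end{prop}

\begin{proof}
Fix $t$ and let $\Psi_\pm=\pm\lambda\Psi$. By \eqref{fl} and by the usual exponential martingale inequality, each of the bounds
\begin{align*}
\int_0^t\Psi_\pm\,dW+\int_0^tA\Psi_\pm\,dt'-\frac12\int_0^t\Psi_\pm^2\,dt'&\le\Sigma_t+R,\\
-\int_0^t\Psi_\pm\,dW-\frac12\int_0^t\Psi_\pm^2\,dt'&\le R
\end{align*}
fails with probability at most $e^{-R}$. We add them, take a union over at most $R^6$ times, and use Proposition \ref{ent}. This gives \eqref{av1}. For \eqref{av2}, apply \eqref{av1} to
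\[
\Psi(u)=\frac1{2\pi}\int_0^{2\pi}(a-\pi)G(S(a)u)\,da,
\]
which satisfies $A\Psi=G-\av G$ and $|\Psi|\le\pi\av{|G|}$. \qed
\end{proof}

\section{Growth of Sobolev Norms}
\label{growth}

Fix $\delta\in(0,\frac1{10})$ and set
\[
\Lambda=R^{1-\delta},\qquad T=\Lambda^4 .
\]
A \emph{grid time} is an element of $R^{-2}\N$ which does not exceed $\tau\wedge T$. In this section $X\lesssim Y$ means that $X\le C_\varepsilon R^\varepsilon Y$ for every $\varepsilon>0$. Constants may now also depend on $\delta$. In the lemmas we assume that $u\in\VV_N$, $b^{-1}\le Q\le b$ and $K\le R^2$.

\subsection{The Drift of the Kinetic Energy}

The central quantity is
\begin{align*}
Z(u)=\sum_{k\ne l}\frac{I_k^2I_l}{(k-l)^2}.
\end{align*}
Let $g^\omega_{k,\Omega}$ be the sum of $\theta_\omega u_{k_1}\bar u_{k_2}u_{k_3}$ over the quadruples with $k_4=k$ and the given value of $\Omega$. We write $g_{k,\Omega}$ when $\theta_\omega=1$. For $|k|\le N$ we have $g_k=(2Q-I_k)u_k+\sum_{\Omega\ne0}g_{k,\Omega}$. The map $S(a)$ multiplies $g^\omega_{k,\Omega}$ by $e^{-\bi a(k^2+\Omega)}$, so \eqref{AB} gives
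\begin{align}\label{avB}
\av{BF_\omega}=-4\,\mathrm{Re}\sum_{|k|\le N}\sum_{\Omega\ne0}\Omega^{-1}g^\omega_{k,\Omega}\,\overline{g_{k,\Omega}} .
\end{align}

\begin{lm}\label{pos}
We have $|\av{BF}-2Z|\le CR^{-14}$.
\end{lm}

\begin{proof}
Allow all $k_4=k\in\Z$ in \eqref{avB}. This changes the sum by at most $4\av{\|g-\Pi_Ng\|_{L^2}^2}\le CR^6N^{-2}\le CR^{-14}$. Since $\Omega=-2(k_1-k_2)(k_3-k_2)$, the extended sum equals
\begin{align*}
2\sum\frac{u_{p_1}u_{p_2}u_{p_3}\bar u_{q_1}\bar u_{q_2}\bar u_{q_3}}{(p_1-q_1)(p_2-q_1)},
\end{align*}
taken over $\sum p_i=\sum q_i$ and $\sum p_i^2=\sum q_i^2$, with $q_1\notin\{p_1,p_2\}$. Under these constraints, $\prod(p_i-y)-\prod(q_i-y)$ is a constant $c$, independent of $y$.

If $c\ne0$, then no $p_i$ equals any $q_j$, and the coefficient is $2(p_3-q_1)/c$. Its average over the permutations of $p$ and of $q$ is zero. So these terms cancel.

If $c=0$, then $p_3=q_1$ and $\{p_1,p_2\}=\{q_2,q_3\}$, and the monomial is $I_{p_1}I_{p_2}I_{p_3}$. The terms with three distinct indices cancel, because the cyclic sum of $1/((p_1-p_3)(p_2-p_3))$ vanishes. The terms with $p_1=p_2$ add up to $2Z$. \qed
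\end{proof}

\begin{lm}\label{win}
Let $J$ be an interval of at most $D$ integers, where $D\ge2$. Put $\mu=\sum_JI_k$ and $\mu'=\mu-\max_JI_k$, and let $Z_J$ be the part of $Z$ with $k,l\in J$. Then
\[
\mu^2\mu'\le CD^2(\log D)^3Z_J .
\]
In particular, for $D\ge2$,
\begin{align}\label{low}
\|\Pi_Du\|_{L^2}^6\le CD^2(\log D)^3Z .
\end{align}
Both bounds hold for every odd $u\in L^2$.
\end{lm}

\begin{proof}
The modes with $I_k\le\mu/(2D)$ carry at most $\mu/2$. The others fall into $O(\log D)$ classes of the form $\{\beta<I_k\le2\beta\}$, and one class carries at least $c\mu/\log D$.

If this class has one element, we use $Z_J\ge(\max_JI_k)^2\mu'/D^2$. If it has $r\ge2$ elements, the $r-1$ gaps between them add up to at most $D$. By convexity, their inverse squares add up to at least $(r-1)^3/D^2$. Hence $Z_J\ge\beta^3(r-1)^3/D^2\ge c\mu^3/(D^2(\log D)^3)$.

For \eqref{low} take $J=[-D,D]$. Since $I_{-k}=I_k$ and $I_0=0$, we have $\mu'\ge\mu/2$. \qed
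\end{proof}

Taking $D=CR$ in \eqref{low}, we see that $R^{-2}\lesssim Z\le Q^3$.

Let $\nu(\Omega)$ be the number of integer pairs with $2mn=\Omega$. We use the divisor bound $\nu(\Omega)\le C_\varepsilon|\Omega|^\varepsilon$, as in \cite{Bou93}. Call an integer $k$ \emph{dilute} if
\begin{align}\label{dil}
\sum_{|l-k|\le D}I_l\le\frac{8D}\Lambda\qquad\text{for all integers }D\ge1,
\end{align}
and call a quadruple dilute if its hull contains a dilute integer. Define
\begin{align*}
Z_1=\sum_\bk\frac{\nu(\Omega)}{|\Omega|}I_{k_1}I_{k_2}I_{k_3},
\end{align*}
and let $Z_1'$ be the same sum restricted to dilute quadruples.

\begin{lm}\label{sums}
We have $Z_1\lesssim Z$ and $Z_1'\lesssim\Lambda^{-1}Z^{1/2}$. If $|\theta_\omega|\le1$, then
\begin{align}\label{est}
\av{(AF_\omega)^2}\lesssim1,\qquad\av{|BF_\omega|}^2\lesssim Z .
\end{align}
If in addition $\theta_\omega$ is supported on dilute quadruples, then
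\begin{align}\label{est2}
|\av{BF_\omega}|\lesssim\Lambda^{-1/2}Z^{3/4}.
\end{align}
\end{lm}

\begin{proof}
The terms with $\max(|m|,|n|)>R^{10}$ contribute $O(R^{-5})$ to $Z_1$, which is acceptable in both bounds. For dyadic $D\le R^{10}$, put $h_D(l)=D^{-1}\sum_{0<|m|<2D}I_{l+m}$.

Split $\Z$ into intervals $J_0$ of $D$ integers, and let $J$ be the $2D$-neighborhood of $J_0$. With the notation of Lemma \ref{win},
\[
\sum_{l\in J_0}I_lh_D(l)^2\le D^{-2}\sum_{l\in J}I_l(\mu-I_l)^2\le2D^{-2}\mu^2\mu'\lesssim Z_J .
\]
The intervals $J$ have bounded overlap, so $\sum_lI_lh_D(l)^2\lesssim Z$.

Take $l=k_2$ in $Z_1$. The terms in which $|m|$ and $|n|$ have dyadic sizes $D_1\le D_2$, in either order, contribute
\[
\lesssim\sum_lI_lh_{D_1}(l)h_{D_2}(l)\lesssim Z .
\]
For a dilute quadruple, $l$ lies within $4D_2$ of a dilute integer, so $h_{D_2}(l)\le C/\Lambda$. These terms contribute $\lesssim\Lambda^{-1}\sum_lI_lh_{D_1}(l)\lesssim\Lambda^{-1}Z^{1/2}$. Summing over the $O((\log R)^2)$ pairs $(D_1,D_2)$ gives the first two bounds.

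Next, $g^\omega_{k,\Omega}$ has at most $\nu(\Omega)$ terms. Hence
\begin{align}\label{gk}
|g^\omega_{k,\Omega}|^2\le\nu(\Omega)\sum\theta_\omega^2I_{k_1}I_{k_2}I_{k_3},
\end{align}
with the sum over the same quadruples. Since $\nu(\Omega)\le C_\varepsilon\max_{j\le3}|k_j|^\varepsilon$ and $K\le R^2$, we get $\sum_{k,\Omega}|g^\omega_{k,\Omega}|^2\lesssim1$. By orthogonality in $a$,
\[
\av{(AF_\omega)^2}\le Q\sum_{k,\Omega}|g^\omega_{k,\Omega}|^2\lesssim1,\qquad\av{\|\Pi_Ng\|_{L^2}^2}\lesssim1,
\]
and
\[
\av{|BF_\omega|}^2\le16\,\av{\|\Pi_Ng\|_{L^2}^2}\sum_{k,\Omega}\Omega^{-2}|g^\omega_{k,\Omega}|^2\lesssim Z_1 .
\]
This proves \eqref{est}. Under the support assumption, \eqref{avB} and \eqref{gk} give $|\av{BF_\omega}|\le4(Z_1Z_1')^{1/2}$, which is \eqref{est2}. \qed
\end{proof}

We record a consequence for stochastic integrals. Let $H$ be admissible with $\av{H^2}\lesssim1$ on the set considered in the lemmas. Apply \eqref{av2} with $G=H^2$ and $\lambda=1$. With high probability, $\int_0^tH^2\,dt'\lesssim\Lambda^4$ at all grid times. By the exponential martingale inequality, with high probability we then have, at all grid times,
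\begin{align}\label{mart}
\Big|\int_0^tH\,dW\Big|\le\frac1{2\Lambda^2}\int_0^tH^2\,dt'+\Lambda^2(\log R)^2\lesssim\Lambda^2 .
\end{align}

\begin{prop}\label{intZ}
With high probability, $\int_0^tZ\,dt'\le R^2$ at all grid times.
\end{prop}

\begin{proof}
By \eqref{mod}, the bound $|F|\le C$, and \eqref{mart} with $H=AF$,
\[
\int_0^tBF\,dt'\le R^2+o(R^2).
\]
Apply \eqref{av2} with $G=BF$ and $\lambda=R^{-1/20}$. Lemma \ref{pos} and \eqref{est} give
\begin{align*}
2\int_0^tZ\,dt'\le\int_0^tBF\,dt'+o(1)\int_0^tZ\,dt'+CR^{1.95},
\end{align*}
and the claim follows for large $R$. \qed
\end{proof}

\subsection{An Upper Bound for the Kinetic Energy}

We now replace $K$ by a functional whose gradient is an affine function of $k$ on every dense cluster of modes. Since momentum and charge are conserved, interactions inside a cluster do not change it.

Let $\ell$ range over the half-integers with $|\ell|<5N$, and put
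\begin{align*}
Y_\ell=\sum_{k>\ell}I_k-\frac Q2,\qquad X_\ell=2\ell+\Lambda Y_\ell .
\end{align*}
Let $\widehat X$ be the Euclidean projection of $X$ onto the cone $\mathcal K$ of nondecreasing vectors, and define
\begin{align*}
\Theta(u)=\frac1{2\Lambda}|\widehat X|^2 .
\end{align*}
We use the following standard facts (see \cite[Chapter 1]{BBBB72} for the isotonic regression).
\begin{itemize}
\item The map $X\mapsto\widehat X$ is Lipschitz and is the gradient of $\frac12|\widehat X|^2$. Also $|\widehat X|^2=|X|^2-\mathrm{dist}(X,\mathcal K)^2$.
\item Call a maximal interval on which $\widehat X$ is constant a \emph{block}. The partial sums of $X-\widehat X$, taken from the left, are nonnegative and vanish at the end of each block.
\end{itemize}
In particular $\widehat X=PX$, where $P$ is the orthogonal projection that averages over each block. Let $\phi$ be a weight with $\phi(k+1)-\phi(k)=\widehat X_{k+1/2}$. The objects $P$ and $\phi$ depend on $u$ only through the $I_k$, so they are constant on the orbits of $S$. An integer $k$ is a \emph{break point} if $\widehat X_{k+1/2}>\widehat X_{k-1/2}$.

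\begin{lm}\label{iso}
\begin{enumerate}
\item $\Theta=K+O(\Lambda R)+c(Q,N,\Lambda)$.
\item Every break point in $[-N,N]$ is dilute.
\item We have $0\le\theta_\phi\le1$, and $\theta_\phi$ is supported on dilute quadruples.
\end{enumerate}
\end{lm}

\begin{proof}
Write $Y=Y^0+r$, where $Y^0_\ell=-\frac Q2\,\mathrm{sgn}\,\ell$. Then
\[
\sum2\ell\,r_\ell=K,\qquad|r_\ell|\le Q,\qquad\sum|r_\ell|=\sum|k|I_k\le CR .
\]
Hence $\frac1{2\Lambda}|X|^2=K+O(\Lambda R)+c(Q,N,\Lambda)$. The vector $(2\ell+\Lambda Y^0_\ell)$ becomes nondecreasing if its entries with $|\ell|\le\Lambda Q/4$ are replaced by zero. Therefore $\mathrm{dist}(X,\mathcal K)^2\le C\Lambda^3+C\Lambda^2R$. This proves the first claim.

Let $k\in[-N,N]$ be a break point and $1\le j\le4N$. The mean of $X$ over the $j$ indices just to the right of $k$ is at least $\widehat X_{k+1/2}$. The mean over the $j$ indices just to the left is at most $\widehat X_{k-1/2}$. Since $X_{l+1/2}-X_{l-1/2}=2-\Lambda I_l$, it follows that
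\begin{align}\label{brk}
0<\widehat X_{k+1/2}-\widehat X_{k-1/2}\le\frac1j\sum_{i=0}^{j-1}\ \sum_{|l-k|\le i}(2-\Lambda I_l).
\end{align}
With $j=2D$ this gives \eqref{dil} for $D\le2N$. For larger $D$, \eqref{dil} is trivial.

With $j=1$, \eqref{brk} shows that the second differences of $\phi$ lie in $[0,2]$. They vanish except at break points. Since $2\theta_\phi$ is an average of second differences at points of the hull, the third claim follows. \qed
\end{proof}

Let $\ff_\ell=F_\omega$ for $\omega=\mathbf 1_{(\ell,\infty)}$. Then $BY=-\frac12A^2\ff$ and $\widehat X\cdot\ff=F_\phi$. Below, $BF_\phi$ means $\widehat X\cdot B\ff$, that is, formula \eqref{AB} with $\omega=\phi$. Define
\begin{align*}
G_*=\frac\Lambda2|PA\ff|^2,\qquad\Psi_*=\frac\Lambda2\,PA\ff\cdot\ff .
\end{align*}
The functions $AF_\phi$, $BF_\phi$, $G_*$ and $\Psi_*$ are admissible.

\begin{lm}\label{hess}
We have $\av{G_*}\lesssim\Lambda^{-1}Z^{1/2}$ and $\Psi_*^2\le\pi^2G_*\av{G_*}$.
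\end{lm}

\begin{proof}
By \eqref{AB}, $A\ff=-\sum_\bk\Omega^{-1}u_\bk\,\chi_\bk$, where
\[
\chi_\bk(\ell)=\mathbf 1_{k_1>\ell}-\mathbf 1_{k_2>\ell}+\mathbf 1_{k_3>\ell}-\mathbf 1_{k_4>\ell}.
\]
The vector $\chi_\bk$ is supported in the hull. It has $2\min(|m|,|n|)$ nonzero entries, all equal to $\pm1$, and they add up to zero.

If $\bk$ is not dilute, then its hull contains no break point. So $\chi_\bk$ is supported in one block, and $P\chi_\bk=0$. We may therefore keep only dilute quadruples and then drop $P$. Orthogonality in $a$ and the Cauchy--Schwarz inequality give
\begin{align*}
\av{|PA\ff|^2}\le\sum_{m,n}\frac{\nu(\Omega)}{\Omega^2}\sum_\ell
\Big({\sum}'|\chi_\bk(\ell)|\,I_{k_1}I_{k_2}I_{k_3}\Big)\Big({\sum}'|\chi_\bk(\ell)|\,I_{k_4}\Big),
\end{align*}
where $\sum'$ runs over the dilute quadruples with the given $m$ and $n$.

If the last sum is not zero, then $\ell$ lies within $|m|+|n|$ of a dilute integer. The indices $k_4$ in that sum are distinct and lie within $|m|+|n|$ of $\ell$. By \eqref{dil}, the sum is at most $C\max(|m|,|n|)/\Lambda$. Summing over $\ell$, we obtain $\av{G_*}\le CZ_1'$, and Lemma \ref{sums} applies.

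Finally, $\av{P\ff}=0$, so $|P\ff|\le\pi\av{|PA\ff|}$. This gives the second bound. \qed
\end{proof}

\begin{prop}\label{up}
With high probability, $\sup_{t\le T}K(u(t))<R^2$ and $\int_0^TZ\,dt\le2R^2$.
\end{prop}

\begin{proof}
The process $X$ is $C^1$ in time, with derivative $\Lambda BY$. So $\widehat X$ is Lipschitz in time, and $\frac d{dt}\Theta=\widehat X\cdot BY$. There are finitely many possible projections $P$. On the set of times where a given one occurs, the Lipschitz functions $\widehat X$ and $PX$ agree. Hence $\frac d{dt}\widehat X=\Lambda PBY$ for almost every $t$. The product rule for $\widehat X\cdot\ff$ now gives
\begin{align*}
d(\Theta+F_\phi)&=AF_\phi\,dW+\Big(BF_\phi-\frac\Lambda2PA^2\ff\cdot\ff\Big)dt\\
&=AF_\phi\,dW+\big(BF_\phi+G_*-A\Psi_*\big)dt .
\end{align*}

We estimate each term, with high probability and at all grid times. By \eqref{cs} and Lemma \ref{iso}, $|F_\phi|\le C$. By \eqref{est} and \eqref{mart}, the stochastic integral is $\lesssim\Lambda^2$. Proposition \ref{intZ} and H\"older's inequality give
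\begin{align*}
\int_0^tZ^{3/4}\,dt'\le\Lambda R^{3/2},\qquad\int_0^tZ^{1/2}\,dt'\le\Lambda^2R .
\end{align*}
Using \eqref{av2} with $\lambda=R^{-1/20}$, together with \eqref{est} and \eqref{est2}, we get
\begin{align*}
\Big|\int_0^tBF_\phi\,dt'\Big|\lesssim\Lambda^{1/2}R^{3/2}+R^{1.95}.
\end{align*}
By Lemma \ref{hess}, $\av{G_*}\lesssim1$ and $\Psi_*^2\lesssim G_*$. Using \eqref{av1} and \eqref{av2} with $\lambda=1$, we get
\begin{align*}
\int_0^tG_*\,dt'+\Big|\int_0^tA\Psi_*\,dt'\Big|\lesssim\int_0^t\av{G_*}\,dt'+R^{1.9}\lesssim\Lambda R+R^{1.9}.
\end{align*}
Since $Q$ is conserved, Lemma \ref{iso} now yields
\begin{align*}
K(u(t))\lesssim R^{2-\delta/2}+R^{1.95}.
\end{align*}

For large $R$ it follows that $K\le R^2/2$ at all grid times. Up to time $\tau$ we have $|\frac d{dt}K|\le C\|u\|_{L^\infty}^2K\le CR^3$, so $K$ changes by $O(R)$ in one grid step. Therefore $K$ does not reach $R^2$ on $[0,T]$. The bound on $\int_0^TZ\,dt$ follows from Proposition \ref{intZ} and $Z\le Q^3$. \qed
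\end{proof}

\subsection{The Growth Law}

We return to Eq. \eqref{nls}. A set $\mathcal T\subset\R_+$ has \emph{density one} if $|\mathcal T\cap[0,T]|/T\to1$ as $T\to\infty$.

\begin{tm}\label{main}
Let $s\ge2$, $c_0>0$ and $u_*\in H^s$. Let $u$ be the solution of Eq. \eqref{nls} on $(0,\pi)$ with Dirichlet boundary conditions, whose initial datum is the sum of $u_*$ and the Gaussian series \eqref{data}. Then the following statements hold almost surely.
\begin{enumerate}
\item For every $\varepsilon\in(0,\frac14)$ and all sufficiently large $T$,
\begin{align}\label{res}
\sup_{t\le T}\|u(t)\|_{H^1}\le T^{\frac14+\varepsilon},\qquad
\frac1T\int_0^T\big\|\Pi_{T^{1/4-\varepsilon}}u(t)\big\|_{L^2}^6\,dt\le T^{-\varepsilon}.
\end{align}
\item There is a set $\mathcal T$ of density one such that, as $t\to\infty$ in $\mathcal T$, $u(t)$ converges weakly to $0$ in $L^2$ and
\begin{align*}
\frac{\log\|u(t)\|_{H^r}}{\log t}\longrightarrow\frac r4,\qquad0<r\le1 .
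\end{align*}
For $r>1$ the lower limit is at least $r/4$.
\end{enumerate}
\end{tm}

\begin{proof}
By the Cameron--Martin theorem, translation by $u_*$ turns the law of \eqref{data} into an equivalent measure. So we may take $u_*=0$.

Fix $b$ and $\delta$. Consider the event that $Q(u_0)>b^{-1}$, $K(u_0)<b$, and
\begin{align*}
\sup_{t\le R^{4-4\delta}}K(u(t))>R^2\quad\text{or}\quad\int_0^{R^{4-4\delta}}Z(u(t))\,dt>2R^2 .
\end{align*}
The Galerkin solutions converge in $H^1$, and $Z$ is continuous. On this event the same inequalities therefore hold for Eq. \eqref{gal} for all large $N$. By Fatou's lemma and Proposition \ref{up}, the event has probability at most $CR^{-1/20}$.

Apply the Borel--Cantelli lemma with $R=2^j$, and then let $b\to\infty$ and $\delta\to0$ along sequences. Almost surely, for every $\varepsilon>0$ and all large $T$,
\begin{align*}
\sup_{t\le T}K(u(t))+\int_0^TZ(u(t))\,dt\le T^{\frac12+\frac\varepsilon2}.
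\end{align*}
This gives the first bound in \eqref{res}. The second follows from \eqref{low} with $D=T^{1/4-\varepsilon}$.

By \eqref{res}, for each $j\ge5$ the set of times with $\|\Pi_{t^{1/4-1/j}}u(t)\|_{L^2}>1/j$ has density zero. A diagonal argument gives a set $\mathcal T$ of density one whose intersection with each of these sets is bounded. Along $\mathcal T$, the charge at frequencies below $t^{1/4-\varepsilon}$ tends to zero for every $\varepsilon>0$. Since $Q>0$ is conserved, we obtain the weak convergence and the lower bounds for all $r>0$. The upper bounds for $r\le1$ follow by interpolation between $L^2$ and $H^1$. \qed
\end{proof}

\begin{rk}
By Fubini's theorem, for almost every fixed initial datum the conclusions hold for almost every Brownian path. Such data are dense in $H^1$ and can have any prescribed Sobolev regularity. Scaling extends the theorem to any bounded interval. Complex conjugation and $W\mapsto-W$ extend it to the defocusing sign.
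\end{rk}

\begin{rk}
Theorem \ref{main} also gives the spatial resolution that a longtime computation needs. Up to time $T$, projecting the solution onto $T^{1/4+\varepsilon}$ modes loses a vanishing part of the charge. Any approximation with values in the span of the first $T^{1/4-\varepsilon}$ modes has relative $L^2$ error at least $1-o(1)$ at most times in $[0,T]$.
\end{rk}

\section{Longtime Behavior of the Lie Splitting Scheme}
\label{scheme}

The Lie splitting scheme of \cite{CHLZ17} with step $\delta t$ is
\begin{align}\label{spl}
\tilde u^n=\exp(\bi\,\delta t\,|u^n|^2)u^n,\qquad u^{n+1}=S(\delta W_n)\tilde u^n .
\end{align}
It is symplectic and conserves the charge. By Proposition \ref{glob}, the mean kinetic energy of the exact solution grows at most polynomially. This is false for the scheme.

\begin{tm}\label{lie}
Let $\delta t>0$, and let $u^0\in H^1$ be deterministic and nonzero. There is a constant $c>0$ such that the scheme \eqref{spl} satisfies $\E K(u^n)\ge ce^{cn}$ for all $n\ge0$.
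\end{tm}

\begin{proof}
Put $\rho=|u|^2$, $V=\frac12\int\rho^2\,dx$ and $U=\int\rho\rho_x^2\,dx$. A direct computation gives
\begin{align}\label{step}
K(u^{n+1})=K(\tilde u^n)=K(u^n)+\delta t\,AV(u^n)+(\delta t)^2U(u^n).
\end{align}
By orthogonality in $a$ and oddness,
\[
\av V\le Q^2,\qquad\Big\langle\int\rho_x^2\,dx\Big\rangle=\sum_{k,l}(k-l)^2I_kI_l=2QK .
\]
Since $\int\rho_x^2\,dx\le2\sqrt{UK}$, it follows that $\av U\ge Q^2K$.

Let $\mathcal G_n=\sigma(\delta W_0,\dots,\delta W_{n-2})$ for $n\ge1$. The function $\tilde u^{n-1}$, and hence $K(u^n)$, is $\mathcal G_n$-measurable. The increment $\delta W_{n-1}$ is independent of $\mathcal G_n$ and has a smooth positive density modulo $2\pi$. Take the conditional expectation in \eqref{step}, and integrate by parts in the term $AV$. We find constants $c_1,c_2>0$, depending on $\delta t$ and $Q$, such that
\begin{align*}
\E\big[K(u^{n+1})-c_2\,\big|\,\mathcal G_n\big]\ge(1+c_1)\big(K(u^n)-c_2\big).
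\end{align*}

It remains to find $n_0$ with $\PP(K(u^{n_0})>2c_2)>0$. Conditioning on this event and iterating then proves the claim for $n\ge n_0$, and $K\ge Q>0$ covers smaller $n$.

If all increments vanish, then $u^n=\exp(\bi n\,\delta t\,|u^0|^2)u^0$. Its kinetic energy tends to infinity, because $U(u^0)>0$ for a nonzero odd function. Finally, $u^n\in H^1$ depends continuously on the increments, and their law has full support. \qed
\end{proof}

\section{Conclusions}
\label{con}

For the cubic NLS equation with white noise dispersion on an interval, typical solutions transfer all their charge to frequencies $t^{1/4+o(1)}$. Preservation of volume is what makes the averaging behind this law rigorous. It does not ensure that a time discretization has the same growth, as the Lie splitting scheme shows.

Three restrictions remain. The theorem concerns almost every datum, because Proposition \ref{fluc} needs an initial density. The pointwise lower bound is proved only along a set of times of density one. Finally, the Dirichlet condition is needed for \eqref{low}, which fails for the plane waves of the periodic problem. We do not treat the problem on the whole line.

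\end{document}
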